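# A minimal model program for Lagrangian pinwheels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We run Mori's program on an arbitrary collection of disjoint Lagrangian pinwheels in an arbitrary closed symplectic 4-manifold. Up to deformation of the symplectic form, every collection is produced by local almost toric operations from one of three sources: a collection in $\mathbb{CP}^2$, the empty collection in an $S^2$-bundle, or a nef collection in a minimal manifold. We deduce that a rational blow-down never lowers the symplectic Kodaira dimension, and we give a homological criterion for it to be minimal. On simply connected minimal surfaces of general type with $p_g>0$, inverse flips turn out to be the only source of unbounded families of pinwheels. We also exhibit a minimal, simply connected, non-spin symplectic 4-manifold that has no Lagrangian $\mathbb{RP}^2$ for any symplectic form inducing its orientation.

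## 1. Introduction

A Lagrangian $(p,q)$-pinwheel is the skeleton of the rational homology ball $B_{p,q}$ [Kho13a]. It is also the vanishing cycle of the Wahl singularity $\frac1{p^2}(1,pq-1)$ [ES18]. We call $p$ its *index*.

So far pinwheels have mostly been studied one ambient manifold at a time. In $\mathbb{CP}^2$ their indices are Markov numbers [ES18], and each type is unique up to Hamiltonian isotopy [ABEHS25]. Uniqueness inside $B_{p,q}$ is the subject of [ABH26]. Adaloglou and Hauber [AH25] determine which forms on $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ carry certain $(n,1)$-pinwheels, under a disjointness hypothesis. The algebraic counterpart for del Pezzo surfaces is treated in [HP10, UZ25].

Beyond rational surfaces, the main problem has been to bound the index [Kho13b]. Evans and Smith [ES20] give a bound when $b^+>1$ and $[\omega]$ is the canonical class. Evans and Urzúa [EU21] use almost toric mutations to show that no bound holds for other forms.

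It is asked in [AH25] whether almost toric fibrations account for all Lagrangians. Most 4-manifolds have no such fibration, so we consider a version that makes sense everywhere.

**Question.** Can every pinwheel be reduced to a restricted kind by almost toric operations performed in open subsets?

For degenerations of algebraic surfaces, such a reduction is provided by the semistable minimal model program [Kaw92, Mor02, HTU17]. We prove that it exists without any complex structure.

### 1.1. Main results

A *collection* $\mathcal L$ is a finite, possibly empty, set of disjoint Lagrangian pinwheels in a closed connected symplectic 4-manifold $X$. The rational blow-up $Y$ replaces each pinwheel by a chain of symplectic spheres. Let $C=\sum C_j$ be the union of these chains. There are unique rational numbers $0<d_j<1$ such that
$$P=K_Y+\sum d_jC_j$$
is orthogonal to every $C_j$. We call $\mathcal L$ **nef** if $P\cdot A\ge0$ for every embedded symplectic sphere $A\subset Y$ with $A^2\geq-1$.

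We use two operations, defined in Section 4.1. Both take place in an open set with an almost toric fibration that has two nodes.

- A **flip** deforms the symplectic form there and replaces the pinwheels inside by at most two pinwheels, lowering $\sum(p-1)$.
- A **contraction** blows down an exceptional sphere there and replaces the pinwheels inside by at most one.

**Theorem A.** *Every pair $(X,\mathcal L)$ is taken by finitely many deformations, flips and contractions to a pair $(X',\mathcal L')$ of one of the following kinds.*

1. *$X'$ is minimal and neither rational nor ruled, and $\mathcal L'$ is nef.*
2. *$X'=\mathbb{CP}^2$.*
3. *$X'$ is an $S^2$-bundle and $\mathcal L'$ is empty.*

In case 2, the collection $\mathcal L'$ has at most three members, and their indices belong to a Markov triple [ES18]. Read backwards, Theorem A therefore generates all collections in all rational and ruled surfaces. There is no restriction on the form, the number of blow-ups or the homology classes. A manifold with $c_1=0$ contains no pinwheels [ES18, Lemma 2.13], so all collections in its blow-ups come from the empty one.

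We can also start from $Y$ and regard $X$ as its rational blow-down. Write $\kappa$ for the symplectic Kodaira dimension.

**Theorem B.** *Let $X$ be a symplectic rational blow-down of $Y$ along disjoint Wahl chains.*

1. *If the resulting collection is nef, then $X$ is minimal and neither rational nor ruled.*
2. *In all cases $\kappa(X)\ge\kappa(Y)$. If $\kappa(Y)\ge 0$, then the minimal models satisfy $c_1^2(X_{\min})\ge c_1^2(Y_{\min})$.*

Dorfmeister [Dor13, Dor15] studied minimality and Kodaira dimension for a single $(-4)$-sphere. For rational $X$, part 2 is due to Park and Shin [PS]; see also [AH25, Corollary 3.10].

The *length* $\ell$ of a pinwheel is the number of spheres in its chain. Only finitely many types $(p,q)$ have a given length. We call a pinwheel **logarithmic** if its rational blow-up has an exceptional class that meets each end sphere once and no other sphere of the chain. For $\ell=1$ this means that it meets the sphere twice. This is the configuration by which a logarithmic transform of a nodal fibre is written as a rational blow-down [FS97, Kaw92].

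**Theorem C.** *Suppose that $b^+(X)>1$. Every member of a nef collection in $X$ is logarithmic or has length at most $4c_1^2(X)+4$.*

*Suppose moreover that the oriented manifold $X$ underlies a simply connected minimal complex surface of general type. Then, for any symplectic form, every collection is obtained by deformations and inverse flips from one in which all lengths are at most $4c_1^2(X)+4$.*

Thus on these surfaces the mechanism found in [EU21] is the only one that produces arbitrarily long pinwheels.

Kronheimer asked whether every simply connected non-spin symplectic 4-manifold contains a Lagrangian $\mathbb{RP}^2$. The counterexample in [AH25] acquires one after a deformation of the form. The simplest case of our analysis gives a counterexample that does not depend on the form.

**Theorem D.** *Let $X$ be obtained from the elliptic surface $E(3)$ by knot surgery on a fibre with the figure-eight knot. Then $X$ is simply connected, non-spin, symplectic and minimal. No symplectic form inducing its orientation admits a Lagrangian $\mathbb{RP}^2$.*

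**Remark.** The local models of Section 4.1 are due to Mori [Mor02] and Hacking–Tevelev–Urzúa [HTU17], and their almost toric description to Evans–Urzúa [EU21]. The new point is that every pair outside the list of Theorem A contains one of them after a deformation. The length estimate adapts the counting arguments of [ES20, RU19] to the nef case.

We do not keep track of the class $[\omega]$, and we do not claim that $(X',\mathcal L')$ is unique. We also obtain no length bound when $Y$ is rational or ruled.

### 1.2. Organization

Section 2 collects background. Section 3 relates holomorphic curves in $X$ and $Y$, and proves Theorem D as a first example. Section 4 constructs flips and contractions from extremal spheres. Section 5 shows that extremal spheres exist and proves Theorem A. Theorems B and C are proved in Section 6, with one combinatorial lemma postponed to Appendix A.

## 2. Preliminaries

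### 2.1. Notation

We identify homology and cohomology by Poincaré duality. An *exceptional class* is the class of an embedded symplectic $(-1)$-sphere. "Rational or ruled" includes blow-ups. A *deformation* of a pair is a smooth family of symplectic manifolds with collections, along which the cohomology class may vary.

We use the following standard facts.

**(F1)** The class of an embedded symplectic sphere $A$ with $A^2\ge-1$ has a nonzero genus zero Gromov–Witten invariant with $A^2+1$ point constraints [McD90]. It is therefore represented by a stable map for every deformation of $\omega$ and every compatible $J$.

**(F2)** Suppose that $Y$ is neither rational nor ruled. Its exceptional classes $E_1,\dots,E_m$ are pairwise orthogonal. The class $K_0=K_Y-\sum E_i$ comes from the minimal model and satisfies $K_0^2\ge0$ and $K_0\cdot\omega\ge0$. If $b^+>1$, then $K_Y$ is represented by a possibly empty $J$-holomorphic cycle for every compatible $J$. The class of a smoothly embedded sphere with $E^2=K_Y\cdot E=-1$ is exceptional. See [McD92, Tau96, Liu96, Li99].

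The Kodaira dimension [Li06] is $-\infty$ for rational and ruled manifolds. Otherwise it is $0$ if $K_0\cdot\omega=0$, it is $1$ if $K_0\cdot\omega>0=K_0^2$, and it is $2$ if $K_0^2>0$.

When $b^+=1$, the *forward cone* consists of the classes $a$ with $a^2\ge0$ and $a\cdot\omega\ge0$. By the light cone lemma, two nonzero classes in it pair non-negatively. They pair to zero only if they are proportional and of square zero.

### 2.2. Recollections of almost toric fibrations

We follow [Sym03, Eva23]. Moving a branch cut changes only the diagram. A nodal slide changes the fibration near the segment of the slide and preserves the symplectic manifold.

The base $\Delta_{p,q}$ of $B_{p,q}$ is the wedge spanned by $(0,1)$ and $(p^2,pq-1)$, with a node on the ray through $(p,q)$. We call its apex a *corner of index $p$*. We allow $p=1$, in which case $B_{p,q}=\mathbb C^2$ and there is no pinwheel. We need two local pictures.

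**(A1)** Suppose that the eigenline of a node meets an edge, and that their primitive directions have determinant $\pm p\neq0$. A visible pinwheel of index $p$ lies over the segment from the node to the edge. Drawing the cut along this segment produces a corner of index $p$.

**(A2)** A node whose eigenline is parallel to an adjacent edge describes the blow-up of a ball centred on the divisor over that edge. Equivalently, one removes a triangular notch from the edge and identifies its two sides. Blowing down fills in the notch [Sym03, §5.4], [Eva23, §9.1].

A rational wedge $\sigma$ is the moment image of a cyclic quotient $\mathbb C^2/G$. A *model* for $\sigma$ is a symplectic manifold $M$ identified with $\mathbb C^2/G$ outside compact sets. Any almost toric base that agrees with $\sigma$ outside a compact set defines a model.

Let $V$ be a symplectic orbifold with a Darboux chart of type $\sigma$ at some point. We write $V[M]$ for the result of replacing a neighbourhood of this point by the corresponding part of $(M,\lambda\omega)$, with $\lambda$ small. Varying $\lambda$, or varying $M$ in a compact family of models, deforms $V[M]$.

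### 2.3. Wahl chains

The chain of a $(p,q)$-pinwheel has self-intersections $-b_j$, where $\frac{p^2}{pq-1}=[b_1,\dots,b_\ell]$. All such chains arise from $[4]$ by reversal and the step $[b_1,\dots,b_\ell]\mapsto[2,b_1,\dots,b_\ell+1]$. In particular,
$$\sum(b_j-2)=\ell+1.\tag{2.1}$$

Let $\alpha_j$ and $\beta_j$ be the determinants of the subchains on the two sides of $C_j$. They are also the values of the primitive normal of the $j$-th edge of the toric resolution on $(0,1)$ and $(p^2,pq-1)$. The $j$-th diagonal entry of the inverse intersection matrix is $-\alpha_j\beta_j/p^2$, and $d_j=1-(\alpha_j+\beta_j)/p^2$. Hence $d_1+d_\ell=1$. With $d_0=d_{\ell+1}=0$, the equations $P\cdot C_j=0$ read
$$b_j(1-d_j)=(1-d_{j-1})+(1-d_{j+1}).\tag{2.2}$$

We orient each chain so that $b_\ell\ge3$. The maximal initial string $C_1,\dots,C_s$ of $(-2)$-spheres is its *tail*. By the recursion, either $\ell=s+1$ and $b_\ell=s+4$, or $\ell>s+1$ and $b_\ell=s+2$.

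**Lemma 2.1.** *We have $\frac1{s+2}\le d_1\le\frac12$. On the tail $d_j=jd_1$, and off the tail $d_j\ge1-d_1$.*

*Proof.* By (2.2), the sequence $d_j$ is concave, and $d_j=jd_1$ for $j\le s+1$. If $\ell=s+1$, then $d_1+d_\ell=1$ gives $d_1=1/(s+2)$. Otherwise (2.2) at $j=\ell$ gives $(s+2)d_1>1$. In both cases $d_{s+1}\ge1-d_1=d_\ell$, and concavity gives the last claim. Finally, $d_1=\frac12$ if $\ell=1$, and $2d_1=d_2<1$ if $\ell>1$. ∎

## 3. Rational blow-ups and holomorphic curves

### 3.1. Blowing up and down in families

Replacing a standard neighbourhood of each pinwheel by the toric cone over $\Delta_{p,q}$ gives a symplectic orbifold $W$. We recover $X$ by inserting the models $B_{p,q}$. We obtain $Y$ by inserting the toric minimal resolutions. With real coefficients,
$$H^2(X)=H^2(W)=\langle C_j\rangle^\perp\subset H^2(Y),$$
and $K=K_X$ corresponds to $P$. We write $A_W$ for the orthogonal projection of $A\in H^2(Y)$ to this subspace.

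Conversely, a linear chain of orthogonally intersecting symplectic spheres has a toric neighbourhood. For a Wahl chain, the rational blow-down restores the truncated corner of $\Delta_{p,q}$ together with its node [Sym01].

**Lemma 3.1.** *The deformation class of $(X,\mathcal L)$ depends only on the deformation class of $(Y,C)$, taken through orthogonal configurations.*

*Proof.* The construction uses the germ along each chain of an identification with the toric model. By the parametric neighbourhood theorem, such a germ extends along any deformation. It remains to connect two germs for the same chain. By Moser's argument, it suffices to deform the induced automorphism of the spheres and their normal bundles to the identity.

We do this for one sphere after another. On $C_1$, the area-preserving maps fixing $C_1\cap C_2$ form a connected group, as do the gauge transformations of the normal bundle. On each later $C_j$, the automorphism is already trivial to first order at $C_{j-1}\cap C_j$. The area-preserving maps with this property that also fix $C_j\cap C_{j+1}$ form a connected group, by Smale's theorem. The based gauge transformations form a connected group because $\pi_2(S^1)=0$. ∎

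### 3.2. Curves in the orbifold

A compatible almost complex structure $J$ on $W$ is *adapted* if it is standard in the Darboux charts near the singular points. It lifts to the complex minimal resolution. Gluing in a small torus-invariant Kähler form identifies this resolution with $Y$ and makes $J$ compatible there.

A *curve in $W$* is an irreducible $J$-holomorphic curve $\Gamma\subset Y$ that is not contained in $C$. We have $\omega\cdot\Gamma_W>0$ and
$$\Gamma_W=\Gamma+\sum\gamma_jC_j,$$
where $\gamma_j$ is positive on the chains that $\Gamma$ meets and zero on the others. Distinct curves therefore satisfy $\Gamma_W\cdot\Gamma'_W\ge0$. Equality holds exactly when their images in $W$ are disjoint.

We also have $K_Y\cdot\Gamma\le K\cdot\Gamma_W$ and $\Gamma^2\le\Gamma_W^2$. By adjunction, a curve with
$$K\cdot\Gamma_W<0\qquad\text{and}\qquad\Gamma_W^2<0$$
is an embedded $(-1)$-sphere in $Y$. We call it an **extremal sphere**.

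**Lemma 3.2.** *Let $A\subset X$ be an embedded symplectic sphere with $A^2\ge-1$, and let $J$ be adapted. Then $[A]$ is a positive combination of classes $\Gamma_W$ of curves in $W$. If $A^2\ge 0$, one of these curves can be required to pass through a given smooth point of $W$.*

*Proof.* We stretch the neck, as in [ES18]. Let $X_\lambda$ be obtained by inserting the $B_{p,q}$ at scale $\lambda$. Choose $J_\lambda$ equal to $J$ outside the inserted cores and fixed on the cores. Since $J$ is cylindrical near the singular points, letting $\lambda\to0$ stretches the necks along the lens spaces.

By (F1) there are $J_\lambda$-holomorphic stable spheres in the class $A$, with the point constraint if it is imposed. Their area does not depend on $\lambda$. By [BEHWZ03], a subsequence converges to a building. Its top level consists of finite energy curves in $W\setminus\operatorname{Sing}W$. These extend over the singular points and lift to $Y$.

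Every class in $H^2(W;\mathbb R)$ is represented by a form supported away from the singular points. Pairing with such forms shows that the limit has class $A$. ∎

The next two lemmas concern any closed symplectic 4-manifold $Y$ that is neither rational nor ruled, with any compatible $J$. Compare [Zha17, ES20].

**Lemma 3.3.** *Let $A$ be a positive combination of $J$-curves that pairs non-negatively with every $J$-curve. Then $K_Y\cdot A\ge0$.*

*Proof.* If $b^+>1$, pair $A$ with a holomorphic representative of $K_Y$. If $b^+=1$, then both $A$ and $K_0$ lie in the forward cone, and $A\cdot E_i\ge0$ by (F1). ∎

**Lemma 3.4.** *There is a normal crossing configuration $Z$ of $J$-holomorphic spheres with the same weighted dual graph as the exceptional set of $m$ successive blow-ups of a complex surface, whose total transforms are $E_1,\dots,E_m$. Moreover, $K_0$ is non-negative on every $J$-curve.*

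*Proof.* Start with the empty configuration. Suppose that we have built one with total transforms $E_1,\dots,E_t$, and put $K'=K_Y-\sum_{i\le t}E_i$.

Let $\Gamma$ be an irreducible curve with $K'\cdot\Gamma<0$. It is not in the configuration, so $n_i=\Gamma\cdot E_i\ge0$. The class $A=\Gamma+\sum n_iE_i$ is orthogonal to the configuration. It is non-negative on every curve other than $\Gamma$, and $A\cdot\Gamma=A^2$. Since $K_Y\cdot A=K'\cdot\Gamma<0$, Lemma 3.3 gives $A^2<0$. On the other hand, adjunction gives
$$A^2+K_Y\cdot A=\Gamma^2+K_Y\cdot\Gamma+\sum n_i(n_i-1)\ge-2 .$$
Hence $A^2=K_Y\cdot A=-1$, the curve $\Gamma$ is an embedded sphere, and every $n_i$ is $0$ or $1$. So $\Gamma$ meets each connected component of the configuration at most once, and does so in a curve of multiplicity one. Adding $\Gamma$ gives a configuration of the same kind, with the new total transform $A$.

The process stops because the total transforms are linearly independent. At that stage $K'$ is non-negative on all curves. The total transforms are represented by smooth spheres, so they are exceptional by (F2). Any further exceptional class $E$ would have $K'\cdot E=-1$, contradicting (F1). Thus $K'=K_0$. ∎

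We will twice use the following formula of Fintushel–Stern and Park [FS97, Par97].

**(F3)** Let $X$ be simply connected with $b^+>1$, and let $\mathcal L$ be one pinwheel of length $\ell$. Consider a spin$^c$ structure on $Y$ whose Chern class restricts to the chain with square $-\ell$, and whose restriction to the lens space extends over $B_{p,q}$. The induced spin$^c$ structure on $X$ has the same Seiberg–Witten invariant. For $\ell=1$, this matches the characteristic classes $c$ of $Y$ with $c\cdot C=\pm2$ bijectively with the characteristic classes of $X$.

### 3.3. A motivating example: Lagrangian $\mathbb{RP}^2$s and Kronheimer's question

For a Lagrangian $\mathbb{RP}^2$, the chain is a single $(-4)$-sphere $C$, and $P=K_Y+\frac12C$. A holomorphic exceptional sphere is extremal exactly when it meets $C$ at most once. If it misses $C$, we can blow it down. If it meets $C$ once, the flip of Section 4 exchanges the $\mathbb{RP}^2$ for a symplectic $(-3)$-sphere.

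In the following proof, the divisibility of $K$ excludes both possibilities. The $\mathbb{RP}^2$ is then forced to be logarithmic.

*Proof of Theorem D.* Let $F$ be the fibre class and put $t=e^F$. By [FS98], $X$ is symplectic and homeomorphic to $E(3)$, and
$$SW_X=\pm(t-t^{-1})(t^2-3+t^{-2})=\pm(t^3-4t+4t^{-1}-t^{-3}).$$
The blow-up formula shows that $X$ is minimal. The canonical class of any symplectic form has invariant $\pm1$ by Taubes's theorem, so it equals $\pm3F$.

Suppose that there is a Lagrangian $\mathbb{RP}^2$. Then $K_Y^2=-1$, so $Y$ has $m\ge1$ exceptional classes. The integral class $4E_i+(C\cdot E_i)C$ is orthogonal to $C$, so it defines an integral class in $X$. The value of $K$ on it is $-4+2\,C\cdot E_i$. Therefore $C\cdot E_i\equiv2\pmod 3$.

If $C$ were a component of the configuration $Z$ of Lemma 3.4, some blow-up would be centred on it. This would give $C\cdot E_i=1$ for some $i$. Hence $C\not\subset Z$, and $C\cdot E_i\ge2$ for all $i$. From
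$$2=K_Y\cdot C=K_0\cdot C+\sum E_i\cdot C$$
we get $m=1$ and $C\cdot E_1=2$.

In the minimal model $Y_0$, the sphere $C$ becomes a nodal or cuspidal sphere in the class $T=C+2E_1$, which has square zero. Smoothing it gives an essential torus. By the adjunction inequality, every basic class $c$ of $Y_0$ has $c\cdot T=0$. So all the basic classes $c\pm E_1$ of $Y$ descend to $X$, and (F3) gives
$$SW_X=SW_{Y_0}\cdot(e^{T/2}+e^{-T/2}).$$
The class $T$ is the difference of two basic classes of $X$, so $T=2kF$ for some integer $k\ne0$. Hence $SW_X$ vanishes at $t=e^{\pi i/(2k)}$. But its only zeros on the unit circle are $\pm1$. ∎

## 4. Constructing flips and contractions

### 4.1. Extremal models

Let $y$ be a primitive integral linear function on $\mathbb R^2$. Let $w_1,w_2$ be primitive vectors with $p_i=-y(w_i)>0$. Set
$$\delta=\det(w_1,w_2),\qquad y_1=y+p_1\det(w_1,\cdot),\qquad y_2=y-p_2\det(w_2,\cdot).$$
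Then
$$p_2^2\,y_1+p_1^2\,y_2=D\,y,\qquad\text{where } D=p_1^2+p_2^2-\delta p_1p_2 .$$

Any polygon with three edges and two corners of indices $p_1,p_2$ has inward normals $y_1,y,y_2$ of this form. Here $-w_i$ is the direction of the eigenline at the $i$-th corner. In the associated toric orbifold, the sphere $S$ over the compact edge satisfies
$$S^2=-\frac{D}{p_1^2p_2^2},\qquad K\cdot S=-S^2-\frac1{p_1^2}-\frac1{p_2^2}=-\frac{\delta}{p_1p_2}.\tag{4.1}$$

The two eigenlines cross inside the polygon exactly when $\delta>0$. In that case we translate and rescale so that the polygon is $\{y,y_1,y_2\ge-1\}$. Its corners are then $w_i/p_i$, and the eigenlines cross at the origin.

If also $D>0$, the polygon is a truncation of the wedge $\sigma=\{y_1,y_2\ge-1\}$. Placing a node near each corner gives a model $M(y;w_1,w_2)$ for $\sigma$, which we call **extremal**. It contains disjoint visible pinwheels of indices $p_1$ and $p_2$.

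**Proposition 4.1** (cf. [Mor02, HTU17, EU21]). *Let $M$ be an extremal model and put $p=\max(p_1,p_2)$. One of the following holds.*

1. *The wedge $\sigma$ is that of some $\Delta_{r,r'}$, and $M$ is a blow-up of $B_{r,r'}$ away from its pinwheel.*
2. *$M$ is connected through models to a model $M^+$ whose base is $\sigma$ truncated by one edge. The two corners of $M^+$ carry nodes and have indices $r_1,r_2$ with $r_1+r_2\le p$.*

*Proof.* After a reflection we may assume that $p_1\ge p_2$. Put
$$p'=y_2(w_1)=\delta p_2-p_1.$$
Since $p_1p'=p_2^2-D$, we have $p'<p_2$.

The shear $u\mapsto u-\det(w_1,u)w_1$ takes the line $\{y_1=-1\}$ to the line $\{y=-1\}$. Apply it to the half-plane $\{\det(w_1,\cdot)\le0\}$. This turns the first cut around, so that it points in the direction $-w_1$. Then slide the first node past the origin.

*Case $p'>0$.* The new cut meets the edge $\{y_2=-1\}$, and the new diagram is that of $M(y_2;w_2,-w_1)$. It has indices $(p_2,p')$ and the same $\delta$ and $D$. The sum of the indices has dropped and their maximum has not grown. We repeat this step until $p'\le0$.

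Once $p'\le 0$, the new diagram is the wedge $\{y,y_2\ge-1\}$. The second node is near its apex, and the first cut runs to infinity.

*Case $p'=0$.* The first eigenline is parallel to the edge $\{y_2=-1\}$. By (A2), we are in case 1 with $r=p_2$.

*Case $p'<0$.* Turn the second cut around as well, by shearing the half-plane $\{\det(w_2,\cdot)\le0\}$. This half-plane contains neither the first node nor its cut. Slide the second node past the origin.

The diagram is now the half-plane $\{y_2\ge-1\}$. The nodes lie on the rays through $-w_1$ and $-w_2$, with cuts running outwards. The function $y_2$ takes the values
$$r_1=p_1-\delta p_2>0,\qquad r_2=p_2$$
on these two vectors. Slide both nodes into $\{y_2>2\}$.

Below the nodes, $y_2$ generates a circle action. For $-1\le h\le1$, let $M_h$ be the symplectic cut that keeps $\{y_2\ge h\}$. Both monodromies fix the origin, so the end of the base of $M_h$ develops onto the end of a translate of $\sigma$. The $M_h$ thus form a family of models, with $M_{-1}=M$.

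In $M^+=M_1$ the origin has been cut away, so the segments from the two nodes to the boundary are disjoint. By (A1) they give corners of indices $r_1$ and $r_2$. Finally, $r_1+r_2=p_1-(\delta-1)p_2\le p$. ∎

**Definition 4.2.** Suppose that $X=V[M]$ with $M$ extremal. Suppose that the members of $\mathcal L$ meeting the inserted region are visible pinwheels of $M$, and include one of index $\max(p_1,p_2)$ if this index exceeds $1$.

- In case 1 of Proposition 4.1, the **contraction** is $V[B_{r,r'}]$.
- In case 2, the **flip** is $V[M^+]$.

In both cases the members of $\mathcal L$ in $M$ are replaced by the visible pinwheels of the new model.

A contraction lowers $b_2(X)$. A flip preserves the deformation class of $X$. It lowers $\sum_{\mathcal L}(p-1)$, because $r_1+r_2-2<p-1$.

**Example.** The data $(p_1,p_2,\delta)=(1,1,1)$ give an ordinary blow-down. The data $(n,1,n-1)$ flip an $(n,1)$-pinwheel to a symplectic $(-n-1)$-sphere. This agrees with the fact that $B_{n,1}$ embeds in a neighbourhood of such a sphere smoothly [Kho14], but not symplectically [AH25].

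### 4.2. The neighbourhood of an extremal sphere

**Lemma 4.3.** *An extremal sphere $\Gamma$ is in one of the following positions.*

1. *It misses $C$.*
2. *It meets exactly one chain, once.*
3. *It meets exactly two chains, once each and in end spheres.*

*Proof.* The configuration $\Gamma\cup C$ is negative definite, and $\sum d_j\,C_j\cdot\Gamma<1$. Suppose that $\Gamma\cdot C\ge2$, and count intersections with multiplicity.

By Lemma 2.1, at most one intersection lies off the tails. At most one lies on a $(-2)$-sphere. Indeed, two such spheres $A$ and $A'$, possibly equal, would give $(A+2\Gamma+A')^2\ge0$.

So $\Gamma$ meets exactly one tail sphere $C_j$ and one non-tail sphere $C'_k$, and $d_j+d'_k<1$. By Lemma 2.1, these spheres lie in different chains. Let $s$ be the length of the tail containing $C_j$.

If $1<j<s$, the class $C_{j-1}+2C_j+C_{j+1}+2\Gamma$ has square zero. If $j=s>1$, then $d_j\ge s/(s+2)\ge\frac12$, while $d'_k\ge\frac12$. Both are impossible, so $j=1$.

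The class
$$C'_k+(s+1)\Gamma+sC_1+(s-1)C_2+\dots+C_s$$
has square $s+1-b'_k$. Hence $b'_k\ge s+2$.

Suppose that $C'_k$ is not an end sphere. Lemma 2.1 gives $d'_{k-1}\ge d'_1$ and $d'_{k+1}\ge1-d'_1$. Then (2.2) yields
$$1-d'_k\le\frac1{b'_k}\le\frac1{s+2}\le d_1,$$
which contradicts $d_1+d'_k<1$. ∎

**Proposition 4.4.** *If there is an extremal sphere, then a deformation of $(X,\mathcal L)$ admits a flip or a contraction. The rational blow-ups before and after this operation are related by blow-ups, blow-downs and deformations.*

*Proof.* The intersections in Lemma 4.3 are transverse and positive. An isotopy of $\Gamma$ makes them orthogonal [Gom95, Lemma 2.3]. The chains that $\Gamma$ misses play no role, and we replace them by their pinwheels. By Lemma 3.1, we may deform $(Y,C)$ and use any toric structure near the remaining chains.

*Positions 1 and 3.* The sphere $\Gamma$ and the chains it meets form a negative definite linear chain. Its toric neighbourhood lies over a neighbourhood of the compact edges of a truncated wedge $\sigma$. Restoring the apex of $\sigma$ gives an orbifold $V$. Scaling the truncation towards the apex shows that $Y$ is a deformation of $V[N]$, where $N$ is a toric resolution of $\sigma$.

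After the rational blow-down, the only compact edge is that of $\Gamma$. In position 1 we perform nodal trades at its two ends. By (4.1), extremality of $\Gamma$ says precisely that $\delta>0$ and $D>0$. So we obtain an extremal model.

*Position 2.* Say that $\Gamma$ meets $C_j$ in a chain of type $(p,q)$. Blowing down $\Gamma$ gives a negative definite linear chain, and we define $\sigma$ and $V$ from it as before. We recover $Y$ by blowing up a ball centred on the image of $C_j$. Shrinking and moving this ball is a deformation of $(Y,C)$. We may therefore assume that $Y=V[N]$, where $N$ is a toric resolution of $\sigma$ with one small blow-up as in (A2).

Near the Wahl chain, the fibration of $N$ is toric and is that of the truncated wedge $\Delta_{p,q}$. The node lies just above the edge of $C_j$, and its eigenline is parallel to that edge.

The rational blow-down restores the corner of $\Delta_{p,q}$, with a second node near the apex. The eigenline of the first node can now be prolonged through the restored corner in both directions. It crosses the ray through $(p,q)$, and it meets the two edges with indices $\alpha_j$ and $\beta_j$. Since $(0,1)+(p^2,pq-1)=p\,(p,q)$, the two eigendirections have determinant $\pm(\alpha_j+\beta_j)/p$.

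Slide the first node towards the edge with the smaller index, and draw its cut to that edge. This slide avoids the pinwheel. It is the almost toric form of the sliding used in [UZ25]. We obtain a polygon with two corners and crossing eigenlines, where
$$p_1=p,\qquad p_2=\min(\alpha_j,\beta_j),\qquad\delta=\frac{\alpha_j+\beta_j}{p}.$$
Moreover,
$$D=p^2-\alpha_j\beta_j=-p^2\,\Gamma_W^2>0 .$$
The model is therefore extremal, and $p_2<p$. So Definition 4.2 applies.

In every position, the new rational blow-up is $V[N']$ with $N'$ a toric resolution of $\sigma$. Any two toric resolutions are related by toric blow-ups, blow-downs and deformations. This proves the last claim. ∎

## 5. Finding extremal spheres

The next statement plays the role of the cone theorem. For smooth almost complex 4-manifolds such a theorem is due to Zhang [Zha17]. We instead follow the ray $\omega+tK$, as in the minimal model program with scaling, and compare $W$ with $X$ by means of Lemma 3.2.

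Call $\omega$ *generic* if it takes different values on different exceptional classes of $X$ and, when $b_2(X)>1$, is not proportional to $K$. This excludes countably many proper subspaces of $H^2(X;\mathbb R)$. It can therefore be arranged by a small deformation supported away from the pinwheels.

**Proposition 5.1.** *Let $\omega$ be generic and let $J$ be adapted. At least one of the following holds.*

- (a) *$K\cdot\Gamma_W\ge0$ for every curve $\Gamma$ in $W$.*
- (b) *There is an extremal sphere.*
- (c) *$X=\mathbb{CP}^2$.*
- (d) *$X$ is an $S^2$-bundle and $\mathcal L$ is empty.*

*Proof.* Assume that (a) and (b) fail. Then some curve has $K\cdot\Gamma_W<0$, and every such curve has $\Gamma_W^2\ge0$. For such a curve, $\Gamma_W$ pairs non-negatively with all curves in $Y$. By Lemma 3.3, $Y$ is rational or ruled. In particular, $b^+(X)=b^+(Y)=1$.

*Step 1: a class of square zero.* Put $a_t=\omega+tK$ for $t\ge0$. If $a_t$ lies in the forward cone, then it is non-negative on every curve in $W$. This is clear when $K\cdot\Gamma_W\ge0$. Otherwise $\Gamma_W$ lies in the forward cone, and the light cone lemma applies.

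Since (a) fails, there is a largest $t_0>0$ for which $a=a_{t_0}$ lies in the forward cone. Then $a^2=0$. By Lemma 3.2,
$$a\cdot E\ge0\quad\text{for every exceptional class }E\text{ of }X.\tag{5.1}$$
From $0=a\cdot\omega+t_0\,a\cdot K$ we see that either $a=0$ or $a\cdot K<0$.

*Step 2: $X$ is rational or ruled.* Suppose not, and write $K=K_0+\sum E_i$ as in (F2), now on $X$. Then $K\cdot\omega\ge0$, so $a\ne0$. The light cone lemma and (5.1) give $a\cdot K\ge0$, a contradiction.

If $b_2(X)=1$, we are in case (c). Assume from now on that $X$ is an $S^2$-bundle over a surface of genus $g$, blown up $k\ge0$ times.

*Step 3: $a$ is a multiple of a fibre class $F$.* We may assume that $a\neq 0$, so that $a\cdot K<0$.

First let $g\ge1$. Put $f=a\cdot F$ and $\mu_i=a\cdot E_i$. Applying (5.1) to $E_i$ and $F-E_i$ gives $0\le\mu_i\le f$. If $f>0$, the equation $a^2=0$ gives
$$a\cdot K=(2g-2)f+\sum_i\frac{\mu_i(f-\mu_i)}{f}\ge0 .$$
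Hence $f=0$, and $a$ is proportional to $F$.

Next let $g=k=0$. On $S^2\times S^2$, both null rays are spanned by fibre classes. On $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ they are spanned by $H\pm E$, and (5.1) selects the fibre class $H-E$.

Finally, let $X=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ with $n\ge2$. There is a standard basis in which $K=-3H+\sum E_i$ and $[\omega]$ is reduced [LL01, KK17]. Write $a=hH-\sum\mu_iE_i$, with $\mu_3=0$ if $n=2$. Reducedness of $[\omega]$ and (5.1) give
$$\mu_1\ge\dots\ge\mu_n\ge0,\qquad h\ge\mu_1+\mu_2+\mu_3 .$$
The inequality $a\cdot K<0$ says that $\sum\mu_i<3h$. Therefore
$$0=a^2\ \ge\ h^2-\mu_1^2-\mu_2^2-\mu_3(3h-\mu_1-\mu_2)\ \ge\ 2(\mu_1\mu_2-\mu_3^2)\ \ge\ 0 .$$
The middle inequality holds because its left side is increasing for $h\ge\mu_1+\mu_2+\mu_3$. The first inequality is strict if $\mu_3>0$, so $\mu_3=0$. Then $h^2=\mu_1^2+\mu_2^2$ and $h\ge\mu_1+\mu_2$ force $a=h(H-E_1)$.

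*Step 4: $k=0$ and $a\ne0$.* If $k\ge1$, there are two exceptional classes $E$ and $F-E$ orthogonal to $a$. Both have area $t_0$, contrary to genericity. Genericity also excludes $a=0$.

*Step 5: $\mathcal L$ is empty.* The class $F$ is a positive multiple of $a$, so it is non-negative on every curve in $W$. The curves that Lemma 3.2 provides for $F$ are thus orthogonal to $F$. Since $b_2(X)=2$, their classes are proportional to $F$. Distinct ones are therefore disjoint in $W$.

One of these curves passes through any given smooth point, so some of them miss all the singular points. By adjunction, such a curve is an embedded sphere in the class $F$. It gives a sphere in $X$ that is disjoint from $\mathcal L$.

Let $L\in\mathcal L$ have index $p$. Then $[L]\cdot F\equiv0\pmod p$. So $[L]$ is a multiple of $F$ in $H_2(X;\mathbb Z_p)$, and $[L]^2\equiv0$. This contradicts the formula $[L]^2\equiv-1\pmod p$ of [AH25, Lemma 2.7]. ∎

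**Corollary 5.2.** *For generic $\omega$ and adapted $J$, the collection $\mathcal L$ is nef if and only if (a) holds. In that case $X$ is minimal and neither rational nor ruled.*

*Proof.* If (a) holds, then $P$ is non-negative on all curves in $Y$. So $\mathcal L$ is nef by (F1). By Lemma 3.2, $X$ contains no symplectic sphere with $A^2\ge-1$, since such a sphere has $K\cdot A<0$. This proves the last claim.

Conversely, nefness visibly excludes (b) and (d). In case (c),
$$K_Y\cdot\omega_Y=K\cdot\omega-\sum d_j\,\omega_Y(C_j)<0.\tag{5.2}$$
So $Y$ is rational or ruled, and contains a symplectic sphere $A$ with $A^2\ge-1$. Since $K_Y\cdot A<0$, a holomorphic representative of $A$ has a component outside $C$. As $K$ is a negative multiple of $\omega$, we get $P\cdot A<0$. Thus nefness excludes (c) as well. ∎

*Proof of Theorem A.* Make $\omega$ generic and choose an adapted $J$. If there is an extremal sphere, apply Proposition 4.4 and start again. Each step lowers the pair
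$$\Big(b_2(X),\ \sum_{\mathcal L}(p-1)\Big)$$
in the lexicographic order, so the process stops. We are then in case (a), (c) or (d) of Proposition 5.1. In case (a), Corollary 5.2 applies. ∎

## 6. Corollaries of Theorem A

### 6.1. Minimality and Kodaira dimension

*Proof of Theorem B.* Nefness is invariant under deformation, because the set of classes of embedded symplectic spheres of square at least $-1$ is invariant. So part 1 follows from Corollary 5.2.

For part 2 we may assume that $Y$ is neither rational nor ruled. By Proposition 4.4, each step of the program changes both $X$ and $Y$ only by blow-ups, blow-downs and deformations. We may therefore replace $(X,\mathcal L)$ by the outcome of Theorem A.

In case 3 of that theorem $Y$ is ruled, and in case 2 it is rational or ruled by (5.2). So $X$ is minimal and $\mathcal L$ is nef.

On $Y$, write $P=K_0+\sum E_i+\sum d_jC_j$. Since $P\cdot C_j=0$,
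$$K^2=P^2=K_0^2+\sum d_j\,K_0\cdot C_j+\sum P\cdot E_i\ \ge\ K_0^2,$$
by Lemma 3.4 and nefness. Also $K\cdot\omega=P\cdot\omega_Y\ge K_0\cdot\omega_Y$. These two inequalities give the theorem. ∎

### 6.2. Bounding nef pinwheels

**Proposition 6.1.** *Let $\{L\}$ be nef, and suppose that its rational blow-up $Y$ is neither rational nor ruled. If $L$ is not logarithmic, then*
$$\ell\le4\big(c_1^2(X)-c_1^2(Y_{\min})\big)+4 .$$

*Proof.* Put $v=K^2-K_0^2$. Since $K^2=K_Y^2+\ell$, the manifold $Y$ has $m=\ell-v$ exceptional classes. We regard the $E_i$ as the divisors of Lemma 3.4. Let $G_i$ be the component of $E_i$ that is created first. Then $E_i\cdot G_i=-1$, and $E_i$ is orthogonal to its other components.

Nefness says that $\sum_jd_j\,E_i\cdot C_j\ge1$, where every $d_j<1$. So $E_i$ has intersection number at least $2$ with the sum of the chain spheres that it does not contain. It follows that $E_i\cdot C\ge1$, with equality only if $G_i\subset C$. In the case of equality we call $E_i$ *bad*.

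By Lemma A.1, at most $\frac\ell2+1$ of the $E_i$ are bad. Using (2.1) and $K_0\cdot C\ge0$, we get
$$\ell+1=K_Y\cdot C\ \ge\ \sum E_i\cdot C\ \ge\ 2(\ell-v)-\Big(\frac\ell2+1\Big).$$
This is the claimed inequality. ∎

*Proof of Theorem C.* Let $\mathcal L$ be nef and let $L\in\mathcal L$. We first check that $\{L\}$ is nef. Choose $J$ as in Corollary 5.2. Apply Lemma 3.2 to the rational blow-up along $L$ alone, with the collection $\mathcal L\setminus\{L\}$. The class of any symplectic sphere of square at least $-1$ becomes a positive combination of curves in $W$ and spheres of the chain of $L$. The class $P$ is non-negative on all of these.

The first assertion now follows from Proposition 6.1 and $c_1^2(Y_{\min})\ge0$.

Now let $X$ underlie a simply connected minimal surface of general type with $b^+>1$. It has exactly two basic classes [Wit94]. They must be $\pm K$, and $K^2>0$. By the blow-up formula no contraction can occur, so Theorem A reaches a nef collection by deformations and flips alone. It remains to exclude logarithmic pinwheels.

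Let $E$ be an exceptional class as in the definition of a logarithmic pinwheel. Then $K\cdot E_W=-1+d_1+d_\ell=0$, and
$$E_W^2=-1+\frac{(pq-1)+(p(p-q)-1)+2}{p^2}=0 .$$
Moreover $E_W\ne0$, because a holomorphic representative of $E$ has a component outside $C$.

The class $K_Y-2E$ is basic. It has the same square as $K_Y$, and its projection has the same square as $P$. Its restriction to the chain therefore has square $-\ell$.

On the lens space, its spin$^c$ structure differs from the canonical one by $1+(pq-1)=pq$ times a generator of $\mathbb Z_{p^2}$. This element lies in the image of $H^2(B_{p,q};\mathbb Z)$, so the structure extends over $B_{p,q}$. By (F3), the class $K-2E_W$ is basic on $X$. Hence $E_W=0$ or $E_W=K$. The first was excluded above, and the second contradicts $K^2>0$. ∎

## Appendix A. Counting bad divisors

We keep the notation of Proposition 6.1. The following is a shortened form of the analysis in [ES20, RU19], using only nefness.

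**Lemma A.1.** *If $L$ is not logarithmic, then at most $\frac\ell2+1$ of the $E_i$ are bad.*

*Proof.* Let $E$ be bad, and let $C^{\mathrm{out}}$ be the sum of the chain spheres not contained in $E$. Then $E\cdot C^{\mathrm{out}}=2$.

The chain spheres in $E$ form one or more maximal intervals. Each place where an interval adjoins $C^{\mathrm{out}}$ contributes at least $1$ to $E\cdot C^{\mathrm{out}}$. Every $(-1)$-curve $\Gamma\subset E$ has $\Gamma\cdot C\ge2$ by nefness. It meets each interval at most once, since $E$ is a tree.

An interval containing neither $C_1$ nor $C_\ell$ would account for all of $E\cdot C^{\mathrm{out}}$. It would then be the only interval, and we would have $\Gamma\cdot C\le1$. So there are one or two intervals, and each contains an end of the chain.

We use the following description of a total transform with a unique $(-1)$-curve. Its components $H_1,\dots,H_n$ are created in order, each by blowing up a point of the previous one, and $H_n$ is the $(-1)$-curve. The components of multiplicity one are those created before the first blow-up of a node; call them $H_1,\dots,H_h$. For a bad divisor, $H_1$ belongs to the chain.

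*Two intervals.* Call them $C_1,\dots,C_t$ and $C_r,\dots,C_\ell$. Then $C_t$ and $C_r$ have multiplicity one, and no other component of $E$ meets $C^{\mathrm{out}}$. Every $(-1)$-curve in $E$ joins the two intervals. So there is only one, $\Gamma$, and it separates $C_t$ from $C_r$.

Both $C_t$ and $C_r$ are among $H_1,\dots,H_h$. For $\Gamma$ to separate them, every blow-up after the creation of $H_h$ must be at a node. Thus $E$ is a linear chain
$$H_1,\dots,H_{h-1},\ \dots,\ \Gamma,\ \dots,\ H_h .$$
The two sides of $\Gamma$ are the two intervals. Reversing the numbering for the moment if necessary, we have $H_h=C_r$. So $\Gamma$ meets $C_\ell$.

On the other side, $\Gamma$ meets $C_1$ or $C_t$. The first possibility makes $L$ logarithmic, so $\Gamma$ meets $C_t$ and $t>1$. Then $C_t=H_{h-1}$, and all the blow-ups of nodes were centred on this curve. It follows that $C_1=H_1$ and $C_\ell$ are both $(-2)$-spheres. This is impossible in a Wahl chain.

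*One interval.* Every $(-1)$-curve in $E$ now meets $C^{\mathrm{out}}$. So there is only one, $\Gamma$. It has multiplicity one, meets the interval once, and meets one further sphere $C_k$ once.

Thus $h=n$, and $E$ is a string of $(-2)$-curves followed by $\Gamma$. The interval contains $H_1$ and $H_{n-1}$, so it is the whole string. It is therefore a part $C_1,\dots,C_t$ of the tail, and $\Gamma$ meets $C_1$ or $C_t$.

Choose a bad $E$ for which $t$ is largest. Every bad divisor has its first component among $C_1,\dots,C_t$, so there are at most $t$ bad divisors. It remains to show that $2t\le\ell+2$. In the formula
$$b_j-2=K_0\cdot C_j+\sum_iE_i\cdot C_j,$$
at most one term is negative, and it then equals $-1$. All $t+1$ total transforms contained in $E$ include $\Gamma$, so they meet $C_k$. Hence $b_k-2\ge t$.

If $k\ne\ell$, we also have $b_\ell-2\ge s\ge t$. Then (2.1) gives $2t\le\ell+1$.

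If $k=\ell$, then $\Gamma$ does not meet $C_1$, since $L$ is not logarithmic. So $\Gamma$ meets $C_t$, and $t$ of these total transforms contain $C_t$ and meet $C_{t+1}$ there. If $t+1<\ell$, this gives $b_{t+1}-2\ge t-1$. If $t+1=\ell$, it gives $b_\ell-2\ge2t$. In both cases (2.1) yields $2t\le\ell+2$. ∎

## References

[ABEHS25] N. Adaloglou, J. Brendel, J. Evans, J. Hauber, F. Schlenk, *Markov staircases*, arXiv:2509.03224.

[ABH26] N. Adaloglou, G. Bargalló i Gómez, J. Hauber, *The nearby Lagrangian conjecture for pinwheels*, arXiv:2605.22473.

[AH25] N. Adaloglou, J. Hauber, *Pinwheels in symplectic rational and ruled surfaces and non-squeezing of rational homology balls*, arXiv preprint, 2025.

[BEHWZ03] F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, *Compactness results in symplectic field theory*, Geom. Topol. 7 (2003).

[Dor13] J. Dorfmeister, *Minimality of symplectic fiber sums along spheres*, Asian J. Math. 17 (2013).

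[Dor15] J. Dorfmeister, *Kodaira dimension of fiber sums along spheres*, Geom. Dedicata 177 (2015).

[ES18] J. Evans, I. Smith, *Markov numbers and Lagrangian cell complexes in the complex projective plane*, Geom. Topol. 22 (2018).

[ES20] J. Evans, I. Smith, *Bounds on Wahl singularities from symplectic topology*, Algebr. Geom. 7 (2020).

[EU21] J. Evans, G. Urzúa, *Antiflips, mutations, and unbounded symplectic embeddings of rational homology balls*, Ann. Inst. Fourier 71 (2021).

[Eva23] J. Evans, *Lectures on Lagrangian torus fibrations*, Cambridge University Press, 2023.

[FS97] R. Fintushel, R. Stern, *Rational blowdowns of smooth 4-manifolds*, J. Differential Geom. 46 (1997).

[FS98] R. Fintushel, R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

[Gom95] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[HP10] P. Hacking, Y. Prokhorov, *Smoothable del Pezzo surfaces with quotient singularities*, Compos. Math. 146 (2010).

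[HTU17] P. Hacking, J. Tevelev, G. Urzúa, *Flipping surfaces*, J. Algebraic Geom. 26 (2017).

[Kaw92] Y. Kawamata, *Moderate degenerations of algebraic surfaces*, Lecture Notes in Math. 1507, Springer, 1992.

[Kho13a] T. Khodorovskiy, *Symplectic rational blow-up*, arXiv preprint, 2013.

[Kho13b] T. Khodorovskiy, *Bounds on embeddings of rational homology balls in symplectic 4-manifolds*, arXiv preprint, 2013.

[Kho14] T. Khodorovskiy, *Smooth embeddings of rational homology balls*, Topology Appl. 161 (2014).

[KK17] Y. Karshon, L. Kessler, *Distinguishing symplectic blowups of the complex projective plane*, J. Symplectic Geom. 15 (2017).

[Li99] T.-J. Li, *Smoothly embedded spheres in symplectic 4-manifolds*, Proc. Amer. Math. Soc. 127 (1999).

[Li06] T.-J. Li, *Symplectic 4-manifolds with Kodaira dimension zero*, J. Differential Geom. 74 (2006).

[Liu96] A.-K. Liu, *Some new applications of general wall crossing formula, Gompf's conjecture and its applications*, Math. Res. Lett. 3 (1996).

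[LL01] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[McD90] D. McDuff, *The structure of rational and ruled symplectic 4-manifolds*, J. Amer. Math. Soc. 3 (1990).

[McD92] D. McDuff, *Immersed spheres in symplectic 4-manifolds*, Ann. Inst. Fourier 42 (1992).

[Mor02] S. Mori, *On semistable extremal neighborhoods*, Adv. Stud. Pure Math. 35 (2002).

[Par97] J. Park, *Seiberg–Witten invariants of generalised rational blow-downs*, Bull. Austral. Math. Soc. 56 (1997).

[PS] H. Park, D. Shin, *Symplectic rational blow-ups on rational 4-manifolds*, arXiv preprint.

[RU19] J. Rana, G. Urzúa, *Optimal bounds for T-singularities in stable surfaces*, Adv. Math. 345 (2019).

[Sym01] M. Symington, *Generalized symplectic rational blowdowns*, Algebr. Geom. Topol. 1 (2001).

[Sym03] M. Symington, *Four dimensions from two in symplectic topology*, Proc. Sympos. Pure Math. 71 (2003).

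[Tau96] C. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).

[UZ25] G. Urzúa, J. P. Zúñiga, *Wahl singularities in degenerations of del Pezzo surfaces*, arXiv:2504.19929.

[Wit94] E. Witten, *Monopoles and four-manifolds*, Math. Res. Lett. 1 (1994).

[Zha17] W. Zhang, *The curve cone of almost complex 4-manifolds*, Proc. Lond. Math. Soc. 115 (2017).
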